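\documentclass[11pt,fleqn]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Anderson localization on the infinite cluster in 2D quantum percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Quantum site percolation on the square lattice is treated rigorously. For an interval of dilutions on the percolating side of the classical threshold, we prove that the tight-binding Hamiltonian has a complete set of exponentially decaying eigenstates and that wave packets do not spread. No energy is excluded, so the quantum percolation threshold differs strictly from the classical one. In the same interval and at almost every energy, the Landauer conductance of an $L\times L$ sample is exponentially small except with probability $\exp(-L^\kappa)$, for every $\kappa<1$. Pendry's law $\exp(-c\sqrt L)$ for rare conducting samples therefore fails there. At the band center the conductance is exactly zero, except with exponentially small probability. The case of weak dilution remains open.
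\end{abstract}

\section{Introduction}

The quantum percolation model describes a particle hopping on a lattice from which a ratio $p$ of the sites has been removed at random \cite{glm,ke}. On the square lattice the remaining sites contain an infinite cluster when $p<p_c\approx0.407$. It has long been expected that this is not enough for quantum transport, i.e.\ that all states stay localized for some $p<p_c$. This is the quantum percolation conjecture. Whether a metal--insulator transition (MIT) occurs at still smaller $p$ is disputed in 2D. None was found in Ref.~\cite{sg}, while Refs.~\cite{dca,dn} report one.

Trav\v enec \cite{tr} computed the Landauer conductance $g$ of samples with side up to $L=180$ and found no sign of MIT, not even at the band center. He also fitted the probability of conducting samples by $\Prob(g>2)\propto\exp(-cL^\kappa)$. The result $\kappa=0.52(11)$ agreed with Pendry's conjecture $\kappa=1/2$ \cite{pen}. All these conclusions are numerical.

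Much less has been proved. The infinite cluster carries finitely supported eigenstates at a dense set of energies \cite{ke,ccf,ves}. They say nothing about the other states, and for 2D bond percolation the density of states has a continuous part in the whole percolating phase \cite{bsv}. Recently Becker and Oltman \cite{bo} proved a form of the conjecture for bond percolation on regular trees: slightly beyond the classical threshold there is no absolutely continuous spectrum. Their proof uses the recursion available on a tree, and it gives neither point spectrum nor absence of spreading. We know of no corresponding result on a Euclidean lattice.

Concerning the Anderson model, a recent preprint \cite{oai} reports pure point spectrum in 2D at every disorder, for the box distribution. For binary potentials, localization is known near the band edge \cite{ds,llz}, and in 2D at large disorder away from some exceptional energies \cite{li}. Potentials with many discrete values were treated at large disorder in Ref.~\cite{imb}. The proofs for discrete disorder need a small parameter and some form of unique continuation, i.e.\ a lower bound on the tails of wave functions. Quantum percolation has no small parameter, and unique continuation is false for it.

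In this paper we prove the quantum percolation conjecture on the square lattice, in the strong form of exponential and dynamical localization in the whole band. We then bound the conductance in the geometry of Ref.~\cite{tr} and show that Pendry's law fails in the same range of $p$.

\section{Model and Method}

Each site of $\Z^2$ is independently vacant with probability $p$ and occupied otherwise. The Hamiltonian is
\begin{equation}
H=\sum_{\langle x,y\rangle}\big(|x\rangle\langle y|+|y\rangle\langle x|\big),
\end{equation}
where the sum runs over pairs of occupied nearest neighbors. Its spectrum lies in $[-4,4]$. Matrix elements that involve a vacant site are set to zero. We write $H_\Lambda$ for the restriction to a set $\Lambda$ and $G_\Lambda=(H_\Lambda-E)^{-1}$. If $E$ is transcendental, $G_\Lambda$ exists for every finite $\Lambda$, and so do all Schur complements used below.

To define the conductance, an $L\times L$ sample with hard walls is placed between two perfect semi-infinite leads of width $L$, as in Ref.~\cite{tr}. Then $g=2\,{\rm Tr}\,t^\dagger t$, where $t$ is the transmission matrix of the open channels.

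Distances are taken in the maximum norm, and $B_h(x)$ is the square of radius $h$ around $x$, with $B_h=B_h(0)$. Two sites \emph{touch} if their distance is one. Occupied paths and clusters use nearest neighbors, while vacant ones use touching sites. The positive constants $c,C$ may change from line to line.

We use two standard facts about site percolation at $p=p_c$.
\begin{itemize}
\item[(F1)] Consider square annuli with a fixed ratio of radii. The maximal number of disjoint occupied crossings has an exponential tail, uniformly in the size. The same holds for vacant crossings.
\item[(F2)] An annulus with radii $h<h'$ has six disjoint crossings, in the cyclic order vacant, occupied, occupied, vacant, occupied, occupied, with probability at most $C(h/h')^{2+c}$.
\end{itemize}
Fact (F1) follows from the Russo--Seymour--Welsh (RSW) estimates \cite{kb} and the inequality for disjoint occurrence \cite{rei}. The same two tools give (F2) from the five-arm bound $C(h/h')^2$ of Refs.~\cite{ksz,nol}. These references are written for the triangular lattice, but the bound rests only on RSW and arm separation \cite{kes} and holds on the square lattice too; see Sec.~8.1 of Ref.~\cite{nol}.

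The method has three parts. First we design a finite pattern, called a filter, which is almost opaque near a given energy. Next we show that close to $p_c$ a large block is typically cut off from its surroundings by at most $K$ filters, where $K$ \emph{does not depend on the filter}. This supplies the small parameter. Finally we remove the resonances of the regions between the filters. They form a perturbation of limited rank, and each new layer of filters lowers this rank with probability at least $1/2$. This replaces unique continuation and the Wegner estimate on large scales.

Several ideas are borrowed. The induction over scales is that of Fr\"ohlich and Spencer \cite{fs}, and keeping random variables in reserve follows Bourgain and Kenig \cite{bk}. Closest to our third part is Imbrie \cite{imb}, who removes resonant eigenvalues one by one through iterated Schur complements, using a lower bound on their tails. Gaining probability $1/2$ from one binary variable at a time also appears in Refs.~\cite{lsz,llz}. The local modification in Lemma~\ref{bridge} is in the spirit of Ref.~\cite{ag}.

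\section{Analytical results}

\begin{theorem}
There are $\delta,m>0$ such that the following holds for $|p-p_c|\le\delta$.
\begin{itemize}
\item[(a)] Almost surely $H$ has an orthonormal basis of eigenfunctions with $|\psi(x)|\le C_\psi e^{-m|x|}$.
\item[(b)] The disorder average of $\sup_t|\langle x|e^{-itH}|y\rangle|$ is at most $C\exp(-|x-y|^{1/7})$.
\item[(c)] For Lebesgue almost every $E$, every $\kappa\in(0,1)$ and all sufficiently large $L$,
\[ \Prob\big(g>e^{-mL}\big)\le\exp(-L^\kappa). \]
\item[(d)] At $E=0$, $\Prob(g\ne0)\le e^{-mL}$ for all sufficiently large $L$.
\end{itemize}
\end{theorem}

The range of interest is $p_c-\delta\le p<p_c$, where the infinite cluster exists. The rest of this section is the proof.

\subsection{Filters}

A word $\tau\in\{0,1\}^\nu$ describes a path of $\nu$ sites in which site $i$ carries a pendant site, or \emph{tooth}, when $\tau_i=1$. Eliminating a tooth adds the potential $1/E$. The Green function $\gamma$ of this graph therefore satisfies
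\begin{equation}\label{tm}
\gamma_{11}=-\frac{\mathcal T_{12}}{\mathcal T_{11}},\qquad
\gamma_{\nu\nu}=\frac{\mathcal T_{21}}{\mathcal T_{11}},\qquad
|\gamma_{1\nu}|=\frac1{|\mathcal T_{11}|},
\end{equation}
where
\[
\mathcal T=T_{\tau_\nu}\cdots T_{\tau_1},\qquad
T_\sigma=\begin{pmatrix}\sigma/E-E&-1\\1&0\end{pmatrix}.
\]

\begin{lemma}\label{words}
Given $N$, $b_0$ and a real $E_0$, there are an open interval $I\ni E_0$ and $N$ words of a common length $\nu\ge3$ with the following property. For each transcendental $E\in I$ there are $b\ge b_0$ and a real $s$ such that, with $u_\sigma=\sigma/E-E-2s$,
\begin{gather}
b^{-1}\le|u_0|,\ |u_1|,\ |u_1-u_0|\le b,\label{u}\\
|\gamma^j_{11}-s|\le b^{-10},\qquad|\gamma^j_{1\nu}|\le b^{-10},\qquad
|\gamma^j_{\nu\nu}-\gamma^{j'}_{\nu\nu}|\ge b^{-1}\quad(j\ne j').\label{gam}
\end{gather}
Here $j,j'$ number the words.
\end{lemma}

\begin{proof}
First let $E=E_0\ne0$. As in Ref.~\cite{bo}, a tooth generates two shears,
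\[
T_1T_0^{-1}=\begin{pmatrix}1&1/E\\0&1\end{pmatrix},\qquad
T_0^{-1}T_1=\begin{pmatrix}1&0\\-1/E&1\end{pmatrix}.
\]
No finite nonempty set of directions is invariant under both. Let $\mathcal X_k$ be the set of images of a given direction under the words of length $k$, so that $\mathcal X_{k+1}=T_0\mathcal X_k\cup T_1\mathcal X_k$. If $|\mathcal X_k|$ were bounded, we would have $T_0\mathcal X_k=T_1\mathcal X_k=\mathcal X_{k+1}$ for all large $k$, and these sets would be invariant under both shears. Hence $|\mathcal X_k|\to\infty$. The same holds for row vectors.

Some word has a matrix $A$ with $|{\rm tr}\,A|>2$. For $|E|>2$ take $T_0$. For $|E|=2$ take $T_1T_0^k$, whose trace grows linearly in $k$. For $|E|<2$ the matrix $(T_1T_0^{-1})^kT_0$ has trace $k/E-E$, and $T_0^{-1}$ is a limit of positive powers of $T_0$.

Thus $A^k=\lambda^kvv'+O(1)$, with $|\lambda|>1$, a column $v$ and a row $v'$. Choose a word $P$ such that $v'P=(\alpha,\beta)$ has $\alpha\neq0$ and $s=-\beta/\alpha$ gives $u_0u_1\ne0$. Choose words $Q_1,\dots,Q_N$ of equal length such that the $Q_jv$ have distinct directions and nonzero first components. Apply Eq.~(\ref{tm}) to $Q_jA^kP$. As $k\to\infty$, we get $\gamma^j_{11}\to s$ and $\gamma^j_{1\nu}\to0$, and the $\gamma^j_{\nu\nu}$ have distinct finite limits. Fix $b$ and then $k$ so that (\ref{u}) and (\ref{gam}) hold strictly. They persist near $E_0$.

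Now let $E_0=0$. Put $x_0=0$ and $x_i=(\tau_i/E-E-x_{i-1})^{-1}$. Then $\gamma_{\nu\nu}=x_\nu$ and $|\gamma_{1\nu}|=\prod_{i\ge1}|x_i|$, while $\gamma_{11}$ is $x_\nu$ of the reversed word. For the word without zeros call this sequence $y_i$; it obeys $y_i\sim E$ as $E\to0$. For a word with a single zero, at a place $2\le k<\nu$, we have $x_k\sim-1/(2E)$, $x_{k+1}\sim2E/3$, and $x_i\sim E$ otherwise. Since $x_i-y_i=x_iy_i(x_{i-1}-y_{i-1})$ for $i>k$,
\[ x_\nu-y_\nu\sim-\tfrac13E^{2(\nu-k)-1}. \]
Take $\nu=30N$ and let word $j$ have its only zero at place $\nu-j$. Put $s=y_\nu$ and $b=|E|^{-2N}$. Then $\gamma^j_{\nu\nu}-s\sim-E^{2j-1}/3$, and both $\gamma^j_{11}-s$ and $\gamma^j_{1\nu}$ are $O(E^{\nu-2})$. Moreover $u_0\sim-3E$ and $u_1\sim1/E$. All the inequalities follow for small $E\neq0$.
\end{proof}

Put $r=\nu+1$. A \emph{filter} is any of the following configurations of $B_r$. The middle row is occupied and is called the wire. Its center is the \emph{port}, its two ends are the \emph{terminals}, and the two paths of $\nu$ sites in between are the \emph{branches}. Each branch, read from the port outwards, carries one of the $N$ words. The port has a variable $\sigma\in\{0,1\}$ and carries a tooth if $\sigma=1$. The tooth of $(x,0)$ sits at $(x,(-1)^x)$. If a site $(x,0)$ with $|x|<r$ has no tooth, an isolated occupied site is put at $(x,3(-1)^x)$ instead. All other sites are vacant.

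The isolated sites serve only to make the $2N^2$ patterns equally probable. They are decoupled in $H$, and we ignore them there.

Fix a square sample $\Lambda$, but keep the configuration on the whole plane. We count filters only in the \emph{tiles} $B_r(z)$, $z\in(2r+1)\Z^2$, and we discard the tiles that meet both $\Lambda$ and its complement. Every site is still within $4r$ of the center of a tile. None of the constants below depends on $\Lambda$.

\subsection{Filters near the classical threshold}

We say that a filter \emph{joins} two vacant clusters if its vacant sites above the wire belong to one of them and those below the wire to the other.

\begin{lemma}\label{bridge}
Let $p=p_c$ and fix the filter design and $\varepsilon>0$. There is $\rho\in(0,1)$ such that for all large $h$ the following has probability at least $1-\varepsilon$. If two distinct vacant clusters of $B_{4h}$ both connect the boundary of $B_{4h}$ to the same square $B_{\rho h}(v)$, $v\in B_h$, then a filter inside $B_{4h}$ joins them.
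\end{lemma}

\begin{proof}
Call a vacant cluster of $B_{4h}$ long if it connects $B_{3h}$ to the boundary. By (F1), the mean number of pairs of long clusters is bounded. A contact of two clusters is a site of $B_{2h}$ that touches both.

\emph{Many contacts.} Suppose that long clusters $\mathcal V_1\ne\mathcal V_2$ have at least $n$ contacts and no filter joins them. At least $cn$ tile centers $z$ lie within $4r$ of a contact. For each of them we modify the configuration in $Q=B_{10r}(z)$.

Follow a path of $\mathcal V_i$ from the boundary of $B_{4h}$ to its first site $a_i$ in $Q$. The sites $a_1,a_2$ do not touch. One position is exceptional: one of them is a corner and the other is at distance two from it. In that case remove from $Q$ the side that contains the corner but not the other site, and define the $a_i$ again. The other site is unchanged and is now next to a corner, so the new position is not exceptional.

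Now $a_1,a_2$ can be continued through the interior of $Q$ by two paths that do not touch each other. Indeed, if they are close, each steps inwards to the touching site farthest from the other, and then runs parallel to the boundary away from the other. Lead the two paths to the middle of the top and bottom sides of the tile, keeping them away from the terminals. Make them vacant, put a filter in the tile, and occupy the rest of $Q$.

The only vacant boundary sites of $Q$ are now $a_1$ and $a_2$. So the new filter joins two distinct long clusters $\mathcal V_i'\subset\mathcal V_i\cup Q$, and every filter that joins them meets $Q$. The new configuration together with the pair $\mathcal V_1',\mathcal V_2'$ therefore determines $z$, the old configuration and the old pair up to a bounded number of choices. Probabilities change by a bounded factor. Hence $cn$ times the mean number of pairs $\mathcal V_1,\mathcal V_2$ as above is at most a constant, which depends on $r$ but not on $h$ or $n$. Fix $n$ so that such a pair exists with probability at most $\varepsilon/2$.

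\emph{Few contacts.} Suppose that two clusters as in the statement have fewer than $n$ contacts. Both cross the annulus with radii $2\rho h$ and $h$ around one of $C\rho^{-2}$ fixed points of $B_h$. Split it into dyadic annuli and delete those that contain a contact. What remains is a union of at most $n$ disjoint annuli, whose ratios of radii have product at least $c2^{-n}/\rho$.

In each of these annuli both clusters have a crossing component. By planar duality each component is flanked on both sides by occupied crossings made of sites that touch it. There are no contacts, so the four occupied crossings are disjoint and the event of (F2) occurs. By independence and a union bound, the total probability is at most $\rho^{-2}\,(C\log(1/\rho))^n\rho^{2+c}$. This is less than $\varepsilon/2$ for small $\rho$.
\end{proof}

Divide the plane into \emph{blocks} of side $M$, where $M$ is a multiple of $2r+1$ and each tile lies in one block. The neighborhood of a block consists of it and the eight blocks around it. A block is \emph{good} if its neighborhood contains a set of at most $K$ filters such that every occupied path from the block to the outside of the neighborhood visits one of their ports. Otherwise it is \emph{bad}. This property of a set of filters does not depend on which of the $2N^2$ patterns appear in the filters.

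\begin{lemma}\label{block}
There are absolute constants $c,K_0>0$ with the following property. For every $K\ge K_0$ and every filter design there are $M$ and $\delta>0$ such that, for $|p-p_c|\le\delta$, each block is bad with probability at most $e^{-cK}$.
\end{lemma}

\begin{proof}
For fixed $M$ the probability is one of finitely many polynomials in $p$. Decreasing $c$ if necessary, we may thus assume $p=p_c$. Take the annulus between the squares of sides $3M/2$ and $5M/2$ concentric with the block. By (F1), it has at most $K$ disjoint occupied crossings, except with probability $e^{-cK}$. Menger's theorem and duality then give a circuit of touching sites around the annulus that is vacant apart from at most $K$ sites. We call these sites defects.

Define scales $h_i=\lfloor\eta_iM\rfloor$, $0\le i\le K^2$, by $\eta_0=1/100$ and $\eta_{i+1}=\rho_i\eta_i/40$. Here $\rho_i$ comes from Lemma~\ref{bridge}. We choose it so that, for large $M$, the conclusion of that lemma holds for all squares $B_{4h_i}(z)$ with $z\in h_i\Z^2$ in the neighborhood, except with probability $e^{-K}/(K^2+1)$. Assume that it holds for all $i$.

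The intervals $(\rho_ih_i/2,10h_i]$ are disjoint, so one of them contains no distance between two defects. For this $i$ the defects form groups of diameter at most $\rho_ih_i/2$, more than $10h_i$ apart. Around each group choose a square $B_{4h_i}(z)$ with one of its defects in $B_{h_i}(z)$. These squares are disjoint.

Consider a maximal arc of the circuit that lies in one of the squares and contains a defect. Its initial and final vacant parts connect the boundary of the square to the group. So they lie in the same vacant cluster of the square, or in two clusters joined by a filter. Replace the arc by a path in the square that is vacant, except possibly for a terminal of this filter.

The replacements preserve the winding number around the block. Hence every occupied path from the block to the outside of the neighborhood visits one of at most $K$ terminals. We may take the path self-avoiding. A terminal has at most two occupied neighbors, so the path runs along the whole wire and visits the port.
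\end{proof}

\subsection{Removal of resonances}

We fix the constants in the following order. First $K$ is a large absolute constant, $N=\lceil e^K\rceil$ and $b_0=200K$. Finitely many intervals $I$ of Lemma~\ref{words} cover $[-4,4]$, and we include the one for $E_0=0$. Each has its own filter, and Lemma~\ref{block} gives its $M$ and $\delta$. The smallest $\delta$ is that of the Theorem. In this subsection $E$ is transcendental and lies in one of the intervals. Until Proposition~\ref{main}, lengths are measured in units of $M$.

Each good block selects a set of filters as in the definition, by a fixed local rule that ignores their patterns. From now on, ports, branches and terminals are those of selected filters inside $\Lambda$. A block contains at most $9K$ ports. Given everything else, the words on the branches and the variables $\sigma$ of the ports are independent and uniform. We reveal everything except the $\sigma$'s. The variable of a port will be revealed only when that port is eliminated.

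A \emph{reduction} consists of a set $Y$ of ports not yet eliminated, and a partition into \emph{cells} of the other occupied sites of $\Lambda$, apart from the teeth of $Y$. No bond may join two different cells, but cells need not be connected. Let $\partial D$ be the set of ports in $Y$ that border the cell $D$. In geometric statements a cell is taken together with these ports and the places of their teeth. Let $X_D$ be the hopping matrix from $Y$ to $D$. The reduction also specifies a splitting
\begin{equation}\label{split}
-X_D^TG_DX_D=-sX_D^TX_D+W_D+R_D
\end{equation}
with real symmetric matrices $W_D,R_D$ supported on $\partial D$, such that
\begin{equation}\label{row}
\sum_D\sum_y|W_D(x,y)|\le b^{-8}\qquad(x\in Y).
\end{equation}
The resonant part $R_D$ may be arbitrarily large. All these data depend only on revealed variables. Since $\sum_DX_D^TX_D=2$, the Schur complement of $H_\Lambda-E$ on $Y$ is
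\begin{equation}\label{schur}
U+W+R,\qquad U={\rm diag}(u_{\sigma_x}),\quad W=\sum_DW_D,\quad R=\sum_DR_D .
\end{equation}
Our aim is to reach $R=0$. A \emph{jump} is a move between two ports that border a common cell.

\begin{lemma}\label{step}
Let $R_D\ne0$ and $w\ge1$. Let $Z$ be the set of ports fewer than $w$ jumps from $\partial D$, and suppose that all other cells bordering $Z$ have zero resonant part. Fuse $Z$, its teeth and all cells bordering $Z$ into one cell $D'$. Then (\ref{split}) can be chosen for $D'$ so that $\rank R_{D'}\le\rank R_D$, with strict inequality with conditional probability at least $1/2$. The sums in (\ref{row}) grow only for $x\in\partial D'$, and by at most $32\,|\partial D|\,|\partial D'|\,b^{3-14w}$.
\end{lemma}

\begin{proof}
Write $R_D=\Phi\Delta\Phi^T$, where $\Delta$ is diagonal and invertible and the columns of $\Phi$ are orthonormal and supported on $\partial D$. Put $Y'=Y\setminus Z$ and $\Gamma=((U+W)_{ZZ})^{-1}$. By (\ref{u}) and (\ref{row}), $\Gamma$ has norm at most $2b$ on $\ell^\infty$. Eliminating $Z$ with the Woodbury identity gives (\ref{split}) for $D'$ with
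\begin{gather*}
W_{D'}=\sum_{D''\subset D'}(W_{D''})_{Y'Y'}-W_{Y'Z}\Gamma W_{ZY'},\qquad R_{D'}=\Psi F^{-1}\Psi^T,\\
\Psi=W_{Y'Z}\Gamma\Phi,\qquad F=\Delta^{-1}+\Phi^T\Gamma\Phi .
\end{gather*}
The rank has not grown. Neither has the sum (\ref{row}): it loses at least $\sum_{z\in Z}|W(x,z)|$ and gains at most $2b\cdot b^{-8}$ times this amount.

Let $\phi$ be the first column of $\Phi$, and let $x$ maximize $|\phi(x)|$, so that $\phi(x)^2\ge1/|\partial D|$. The identity $\Gamma\phi=U^{-1}(\phi-W_{ZZ}\Gamma\phi)$ gives $|(\Gamma\phi)(x)|\ge|\phi(x)|/(2b)$ for all values of the $\sigma$'s. Fix all of them except $\sigma_x$, and let $\Gamma_0,\Gamma_1$ be the two values of $\Gamma$. By the resolvent identity, the two values of $F_{11}$ differ by
\[ |u_1-u_0|\,|(\Gamma_0\phi)(x)|\,|(\Gamma_1\phi)(x)|\ge(4b^3|\partial D|)^{-1}. \]
So with probability at least $1/2$, $F$ has a unit eigenvector $e$ whose eigenvalue satisfies $|\mu|\ge(8b^3|\partial D|)^{-1}$.

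In that case move the term $\mu^{-1}(\Psi e)(\Psi e)^T$ from $R_{D'}$ to $W_{D'}$. What remains has rank less than $\rank R_D$. In the Neumann series for $\Psi e$, all terms with fewer than $w$ factors $W$ vanish. Hence $\|\Psi e\|_\infty\le\sum_{k\ge w}b^{-7k}\le2b^{-7w}$, which gives the stated bound.
\end{proof}

To repeat this step without losing control of the cell sizes, we use the scales $\ell=K,K^{10},K^{100},\dots$ and nested grids of $\ell$-boxes, each made of $\ell\times\ell$ blocks. Only boxes that meet $\Lambda$ are considered. A \emph{chain} is a sequence of cells in which consecutive cells share a port. At each scale we construct a reduction and a set of \emph{marked} boxes with three properties.
\begin{itemize}
\item[(i)] Every cell is either \emph{settled} or \emph{pending}. A settled cell has $R_D=0$ and diameter at most $\ell$. A pending cell lies in a connected union of marked boxes, where boxes that share a corner count as adjacent.
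\item[(ii)] Any $n$ given boxes are all marked with probability at most $\exp(-n\ell^{1/20})$.
\item[(iii)] A chain of $n$ settled cells has diameter at most $a_\ell n+\ell$, with $a_\ell\le4$.
\end{itemize}

\paragraph{The first scale.}
Let $Y$ contain all ports, and let the cells be the connected components. A cell that meets a good block lies in its neighborhood. It thus has diameter at most $3$ and contains $k\le162K$ branches. The Schur complement of $H_D-E$ on its terminals is $S-{\rm diag}(\gamma^{j_1}_{\nu\nu},\dots,\gamma^{j_k}_{\nu\nu})$, where $S$ does not depend on the words $j_1,\dots,j_k$. Call such a cell resonant if this matrix has an eigenvalue of modulus less than $1/(2b)$.

We bound the probability of this as in Ref.~\cite{sto}. Number the words so that $\gamma^j_{\nu\nu}$ increases with $j$. Raising all $j_i$ by one lowers each ordered eigenvalue by at least $1/b$. So each eigenvalue is too small at no more than one point of any line in the direction $(1,\dots,1)$. At most $kN^{k-1}$ such lines cover $\{1,\dots,N\}^k$. Hence the cell is resonant with conditional probability at most $k^2/N$.

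Declare a cell settled if it meets a good block and is not resonant, and put $R_D=0$ in (\ref{split}). All other cells are pending, and for them we put $W_D=0$. By (\ref{gam}), each branch in a settled cell contributes at most $b^{-10}+2kb\cdot b^{-20}$ to the sum (\ref{row}) of its port. These sums are therefore at most $b^{-9}$.

Mark a $K$-box if it contains a bad block or meets a resonant cell. Then (i) holds, and (iii) holds with $a_K=3$. A box is marked with probability at most $K^2e^{-cK}+CK^5e^{-K}$, and this event depends only on sites within distance $10$ of the box. Among any $n$ boxes, at least $n/4$ have independent marks. This gives (ii) for large $K$.

\begin{lemma}\label{sweep}
Assume (i) at scale $\ell$, and let $1\le J\le e^{\sqrt\ell}$. Take a group of at most $J$ marked boxes, more than $3J\ell^6$ away from all other marked boxes. Its pending cells can be absorbed into new cells that lie within $J\ell^6$ of the group and satisfy
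\begin{equation}\label{size}
\sum_{D\ {\rm new}}(\diam D+\ell)\le J\ell^6 .
\end{equation}
With conditional probability at least $1-e^{-J}$, all new cells have $R_D=0$. The sums (\ref{row}) grow only at ports of new cells, and by at most $b^{-10\ell}$. Several such groups can be treated one after another.
\end{lemma}

\begin{proof}
Cells can be united by adding their matrices $W_D$ and $R_D$. Unite the pending cells in each connected component of the group, and call the results new. At this point $\sum(\diam D+\ell^2)\le2J\ell^2$. The total rank of the new $R_D$ is at most $9K\ell^2J\le9J\ell^3$.

Now repeat the following. As long as two new cells are within distance $\ell^2$, unite them. This increases neither the last sum nor the total rank. Then apply Lemma~\ref{step} with $w=\ell$ to a new cell with $R_D\ne0$. Stop when the total rank is zero, or after $40J\ell^3$ applications.

An application absorbs only chains of at most $\ell$ cells attached to $D$. Since $D$ is more than $\ell^2$ away from all other new or pending cells, only old settled cells are absorbed, and $D'$ lies within $\ell^2$ of $D$. So the new cells stay within $40J\ell^5\le J\ell^6$ of the group, and different groups do not interact. The sum grows by at most $2\ell^2$ per application, which gives (\ref{size}).

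Each application lowers the total rank with conditional probability at least $1/2$. By Hoeffding's inequality, the rank is still positive at the end with probability at most $e^{-5J\ell^3}$. Finally, the number of applications and the number of ports of any new cell are at most $2^\ell$. The sums (\ref{row}) thus grow by at most $32\cdot8^\ell b^{3-14\ell}\le b^{-10\ell}$.
\end{proof}

Each port is affected by at most one group per scale. The sums (\ref{row}) therefore stay below $b^{-9}+\sum_\ell b^{-10\ell}<b^{-8}$ throughout.

\paragraph{From $\ell$ to $\ell'=\ell^{10}$.}
Link two marked $\ell$-boxes if their distance is at most $3\ell^7$, and take the linked components as groups. Call an $\ell'$-box crowded if it and its eight neighbors contain more than $\ell$ marked $\ell$-boxes. A group that meets an uncrowded box has at most $\ell$ members, since otherwise $\ell+1$ of them would lie within $4\ell^8<\ell'$ of that box. Its diameter is at most $4\ell^8$.

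Apply Lemma~\ref{sweep} with $J=\ell$ to all these groups. If a group succeeds, its new cells become settled. If it fails, they are pending, and we mark the $\ell'$-boxes within $\ell^7$ of the group. There are at most four of these, and they are mutually adjacent. We also mark all crowded boxes. Then (i) holds at scale $\ell'$.

For (ii), suppose that $n$ given $\ell'$-boxes are marked. We use $\binom ak\le(ea/k)^k$. If at least $n/2$ of them are crowded, at least $n/18$ crowded ones have disjoint neighborhoods. Then at least $n\ell/18$ out of at most $9n\ell^{18}$ given $\ell$-boxes are marked. This has probability at most
\[ \big(162e\,\ell^{17}\exp(-\ell^{1/20})\big)^{n\ell/18}\le e^{-n\ell/18}. \]
Otherwise at least $n/8$ groups have failed, out of at most $9n\ell$ treated groups near the given boxes. This has probability at most $(72e\,\ell e^{-\ell})^{n/8}\le e^{-n\ell/18}$. The sum of the two bounds is less than $e^{-n\sqrt\ell}$, which is (ii) at scale $\ell'$.

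For (iii), we may assume that the chain repeats no cell. A set of diameter at most $\ell'$ meets new cells of at most $9\ell$ groups. By (\ref{size}) and (iii) at scale $\ell$, a chain of $n$ settled cells with diameter at most $\ell'$ thus has diameter at most $a_\ell n+10\ell^8$. Cut a general chain into pieces with diameters in $(\ell'/2,\ell']$ and a remainder of diameter at most $\ell'/2$. This gives (iii) with $a_{\ell'}=a_\ell/(1-20\ell^{-2})$. These numbers stay below $4$, and the induction is complete.

\medskip
We now return to lattice units.

\begin{proposition}\label{main}
Let $0<\kappa<\kappa'<1$, and let $\Lambda$ have side $L\ge L(\kappa,\kappa')$. For every transcendental $E\in[-4,4]$, with probability at least $1-2\exp(-2L^\kappa)$, there is a reduction with $R=0$ in which every chain of $n$ cells has diameter at most $4Mn+L^{\kappa'}$.
\end{proposition}

\begin{proof}
Run the induction up to the largest scale with $\ell^7\le L^{\kappa'-\kappa}$. Then $\ell\ge L^{(\kappa'-\kappa)/70}$. Put $J=\lceil2L^\kappa\rceil$. By (ii), more than $J$ boxes are marked with probability at most $(L^2\exp(-\ell^{1/20}))^J\le e^{-J}$. Otherwise apply Lemma~\ref{sweep} to all marked boxes as one group. It fails with probability at most $e^{-J}$. By (iii) and (\ref{size}), a chain of $n$ cells then has diameter at most $M(4n+\ell+J\ell^6)\le4Mn+L^{\kappa'}$.
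\end{proof}

\subsection{Conductance and rare conducting samples}

\begin{proof}[Proof of (c)]
Let $\psi_a$ be the scattering state with unit incoming flux in channel $a$ of the left lead, and put $\mathcal N(E)=\sum_a\sum_{x\in\Lambda}|\psi_a(x)|^2$. These states are normalized to $2\pi\delta_{aa'}\delta(E-E')$, so Bessel's inequality gives $\int\mathcal N\,dE\le2\pi L^2$. The energies at which the mean of $\mathcal N$ exceeds $L^4$ thus have measure at most $2\pi L^{-2}$. By the Borel--Cantelli lemma, for almost every $E$ this mean is at most $L^4$ for all large $L$. Fix such a transcendental $E$ and take the reduction of Proposition~\ref{main}.

Suppose that a port $x\in Y$ borders no cell meeting the first or last column of the sample. Then $((U+W)\psi_a)(x)=0$, so $|\psi_a(x)|$ is at most $b^{-7}$ times the largest value of $|\psi_a|$ within one jump. A port in the middle third of the sample is at least $cL$ jumps away from such cells. There we get $|\psi_a(x)|\le e^{-cL}\max_\Lambda|\psi_a|$.

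Let $\Omega$ consist of the left lead, the left half of the sample, and all occupied clusters of $\Lambda\setminus Y$ that meet this half. Every bond leaving $\Omega$ has an end in $Y$ and lies in the middle third. The transmitted flux is the current through these bonds, and a bond $xy$ carries at most $2|\psi_a(x)\psi_a(y)|$. Hence
\[ g\le CL^2e^{-cL}\mathcal N(E). \]
By Markov's inequality, $\mathcal N\le e^{cL/2}$ except with probability $L^4e^{-cL/2}$. This proves (c).
\end{proof}

\begin{proof}[Proof of (d)]
Use the filter for $E_0=0$, in which both wire neighbors of the port carry teeth. At $E=0$, the Schr\"odinger equation on a tooth forces the wave function to vanish on its wire site. Let $\Omega$ be the set reached from the left lead by occupied paths that avoid these neighbors of ports. No current leaves $\Omega$. So $g\ne0$ requires an occupied crossing of the sample that avoids all ports.

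For $L>5M$ such a crossing meets no good block, and it yields a self-avoiding path of $n=\lceil L/M\rceil$ bad blocks. Among $n$ blocks, at least $n/16$ are independent. The probability is thus at most $L\,4^ne^{-cKn/16}$, which proves (d) since $K$ is large.
\end{proof}

\subsection{Eigenstates and dynamics}

So far we control wave functions only on the ports. Inside a cell they could be amplified by a state that is very weakly coupled to the ports. The next lemma limits this effect. As in Ref.~\cite{lu}, it uses the fact that the matrices have integer entries.

\begin{lemma}\label{arith}
Let $A$ be a symmetric integer $n\times n$ matrix and $X$ an integer matrix with $n$ rows, both of norm at most $4$. If $E\in[-4,4]$ is not an eigenvalue of $A$, then
\[ \|(A-E)^{-1}X\|\le e^{Cn^2}\big(1+\|X^T(A-E)^{-1}X\|\big). \]
\end{lemma}

\begin{proof}
The matrix $\Theta=\sum_{0\le k<n}A^kXX^TA^k$ is positive semidefinite, has integer entries, and has norm at most $e^{Cn}$. The product of its nonzero eigenvalues is a positive integer, so each of them is at least $e^{-Cn^2}$. Let $\phi=(A-E)^{-1}Xv$ with $\|v\|=1$. By the Cayley--Hamilton theorem, $\phi$ lies in the range of $\Theta$. Iterating $A\phi=E\phi+Xv$ gives $\|X^TA^k\phi\|\le e^{Ck}(1+\|X^T\phi\|)$. Therefore
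\[ e^{-Cn^2}\|\phi\|^2\le\phi^T\Theta\phi\le e^{Cn}(1+\|X^T\phi\|)^2. \qedhere \]
\end{proof}

\paragraph{One energy.}
Take $\Lambda=B_L(x)$ and define
\[ f_x(E)=\sum_{|y-x|=L}G_\Lambda(x,y)^2 . \]
This is a rational function of $E$ of degree at most $CL^2$. We give it the value $\infty$ at its poles. We claim that there is $c_1>0$ such that, for large $L$,
\begin{equation}\label{green}
\Prob\big(f_x(E)>e^{-2c_1L}\big)\le\exp(-L^{1/6})\qquad\text{for every }E\in[-4,4].
\end{equation}

For transcendental $E$, use Proposition~\ref{main} with $\kappa=1/6$ and $\kappa'=1/5$. The sites $x$ and $y$ do not lie in a common cell, so
\[ G_\Lambda(x,y)=\sum_{x',y'\in Y}P(x,x')\,(U+W)^{-1}(x',y')\,P(y,y'). \]
Here $P$ equals $-G_DX_D$ on a cell $D$, the identity on $Y$, and $1/E$ between a port and its tooth. Each cell has at most $CL^{2/5}$ sites. By (\ref{u}), (\ref{split}) and (\ref{row}), we have $|1/E|\le b$ and $\|X_D^TG_DX_D\|\le2b$. Lemma~\ref{arith} therefore bounds the entries of $P$ by $b\exp(CL^{4/5})$.

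The ports $x',y'$ that contribute are $d\ge cL$ jumps apart, and the Neumann series gives $|(U+W)^{-1}(x',y')|\le2b^{1-7d}$. Hence $|G_\Lambda(x,y)|\le\exp(CL^{4/5})\,b^{3-7cL}$. Since $b\ge2$, this proves (\ref{green}) uniformly in transcendental $E$. It extends to all $E$ by Fatou's lemma, because $f_x$ is continuous with values in $[0,\infty]$.

\paragraph{All energies at once.}
The set $\mathcal E_x=\{E\in[-4,4]:f_x(E)\ge2e^{-2c_1L}\}$ is a union of at most $CL^2$ closed intervals. If $\mathcal E_x$ and $\mathcal E_y$ intersect, an endpoint of one of them lies in the other. For $|x-y|>2L$ the two sets are independent. We condition on one and apply (\ref{green}) at its endpoints, obtaining
\begin{equation}\label{two}
\Prob(\mathcal E_x\cap\mathcal E_y\ne\emptyset)\le CL^2\exp(-L^{1/6}).
\end{equation}

Next let $H\psi=E\psi$ with $E\in[-4,4]\setminus\mathcal E_x$. Suppose that $\psi$ is orthogonal to all eigenfunctions of $H$ with energy $E$ that are supported in $\Lambda=B_L(x)$. Then
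\begin{equation}\label{decay}
|\psi(x)|\le2e^{-c_1L}\sum_{|z-x|=L+1}|\psi(z)| .
\end{equation}
To see this, let $\Pi$ project on the kernel of $H_\Lambda-E$. Since $f_x(E)$ is finite, $\Pi|x\rangle$ vanishes on the boundary of $\Lambda$. It is thus zero or an eigenfunction of $H$ supported in $\Lambda$, and so $(\Pi\psi)(x)=0$. Now $(H_\Lambda-E)\psi$ is supported on the boundary of $\Lambda$, and applying the reduced resolvent to it gives (\ref{decay}).

\begin{proof}[Proof of (a)]
We argue as in Ref.~\cite{dk}. By (\ref{two}) and the Borel--Cantelli lemma, the following holds almost surely. For each $x$, all large $L$ and all $y$ with $3L\le|y-x|<3L+3$, the sets $\mathcal E_x$ and $\mathcal E_y$ at scale $L$ are disjoint.

Let $\psi$ be a polynomially bounded solution of $H\psi=E\psi$, $|E|\le4$, orthogonal to all finitely supported eigenfunctions with energy $E$. If $\psi(x)\ne0$, then (\ref{decay}) forces $E\in\mathcal E_x$ for all large $L$. Hence $E\notin\mathcal E_y$, and (\ref{decay}) at $y$ gives $|\psi(y)|\le C_\psi e^{-c_1|y|/4}$.

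For spectrally almost every $E$ there is a nonzero polynomially bounded solution (Sec.~7 of Ref.~\cite{kir}). If $E$ is transcendental, there are no finitely supported eigenfunctions, so this solution decays and $E$ is an eigenvalue. The spectral measure is thus carried by the eigenvalues and the algebraic numbers. This set is countable, so the spectrum is pure point.

In each eigenspace, the Gram--Schmidt procedure gives a finitely supported orthonormal basis for the closed span of the finitely supported eigenfunctions. All vectors of its orthogonal complement decay as just shown.
\end{proof}

\begin{proof}[Proof of (b)]
Let $\Pi_E$ be the eigenprojections of $H$, and put $L=\lfloor|x-y|/3\rfloor$. By (a),
\[ \sup_t|\langle x|e^{-itH}|y\rangle|\le\sum_E|\Pi_E(x,y)|\le1, \]
and the last inequality holds for any two sites. If $E\notin\mathcal E_x$, then (\ref{decay}) applies to $\psi=\Pi_E|y\rangle$, because $y\notin B_L(x)$. If $E\notin\mathcal E_y$, exchange $x$ and $y$. When $\mathcal E_x\cap\mathcal E_y=\emptyset$, summing over $E$ gives $\sum_E|\Pi_E(x,y)|\le CLe^{-c_1L}$. Together with (\ref{two}), this proves (b).
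\end{proof}

\section{Conclusions}

On the square lattice, the appearance of an infinite cluster does not bring quantum transport. For $p_c-\delta\le p<p_c$ the model is an Anderson insulator in the whole band, including the region around $E=0$. In this interval the absence of MIT, inferred numerically in Ref.~\cite{tr}, is now proved for the infinite system. Compared with the result for trees \cite{bo}, we also exclude singular continuous spectrum and obtain exponential and dynamical localization.

Part (c) gives $\Prob(g>2)\le\exp(-L^\kappa)$ for every $\kappa<1$ and large $L$. Pendry's exponent $1/2$ therefore cannot be the asymptotic one in this interval, at almost any energy. The fit of Ref.~\cite{tr} was made for moderate $L$ and farther from $p_c$, so our result does not contradict those data. It does show that the law they suggest is not valid throughout the localized percolating regime.

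The proof gives no useful numerical value of $\delta$, and it leaves open whether localization persists for all $p>0$. Planarity enters through Lemmas~\ref{bridge} and \ref{block}, so an extension to 3D would need a replacement for them.

\end{document}
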